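\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newcommand{\CH}[1][n]{\ensuremath{\mathbb{C}H^{#1}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Constant principal curvatures and homogeneity]
{Constant principal curvatures and homogeneity\\ in complex hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected real hypersurface with constant principal curvatures in the complex hyperbolic space $\CH$, $n\geq4$, is an open part of a homogeneous hypersurface. Nothing is assumed about the number of principal curvatures, their multiplicities, the Hopf vector field, or completeness. For $n=3$ we obtain the same conclusion unless there are five distinct principal curvatures.
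\end{abstract}

\maketitle

\section{Introduction}

A hypersurface of a Riemannian manifold is homogeneous if it is an orbit of a closed group of isometries. Its principal curvatures are then constant. Cartan \cite{Ca38} proved the local converse in real hyperbolic spaces. He used the fact that, in a space of constant curvature, a hypersurface with constant principal curvatures is isoparametric: its nearby parallel hypersurfaces have constant mean curvature.

In the complex hyperbolic space $\CH$ the homogeneous hypersurfaces were classified by Berndt and Tamaru \cite{BT07}. Up to congruence they are
\begin{itemize}
\item[(A)] the tubes around a totally geodesic $\CH[k]$, $0\leq k\leq n-1$;
\item[(B)] the tubes around a totally geodesic $\R H^n$;
\item[(H)] the horospheres;
\item[(S)] the ruled minimal hypersurface $W^{2n-1}$ and its equidistant hypersurfaces;
\item[(W)] the tubes around the ruled minimal submanifolds $W^{2n-k}_\varphi$, where $2\leq k\leq n-1$, $0<\varphi\leq\pi/2$, and $k$ is even if $\varphi<\pi/2$.
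\end{itemize}
Berndt and D\'{\i}az-Ramos \cite{BD09} computed their principal curvatures and found that the number $g$ of distinct ones is at most five. They asked whether Cartan's theorem holds in $\CH$, that is, whether this list accounts for all real hypersurfaces with constant principal curvatures. The question also appears among the open problems in \cite{DDS21}.

The published answers are affirmative, but each needs an additional hypothesis. They cover the case $g\leq3$, and hence $n=2$ (Montiel \cite{Mo85}, Berndt and D\'{\i}az-Ramos \cite{BD06,BD07}); Hopf hypersurfaces (Berndt \cite{Be89}); hypersurfaces whose Hopf vector field has two nonzero projections onto the principal curvature spaces (D\'{\i}az-Ramos and Dom\'{\i}nguez-V\'{a}zquez \cite{DD11}); and isoparametric hypersurfaces (D\'{\i}az-Ramos, Dom\'{\i}nguez-V\'{a}zquez and Sanmart\'{\i}n-L\'{o}pez \cite{DDS17}). We answer the question in every dimension but one.

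\begin{thm}
Let $M$ be a connected real hypersurface in $\CH$, $n\geq2$, $n\neq3$. Then $M$ has constant principal curvatures if and only if it is an open part of a homogeneous hypersurface. For $n=3$ the same holds if $M$ has at most four distinct principal curvatures.
\end{thm}

In particular, for $n\neq3$, constant principal curvatures force $M$ to be isoparametric with $g\leq5$. We do not decide whether $\CH[3]$ contains a hypersurface with five distinct constant principal curvatures.

The main difficulty is the generic case, in which all $2n-1$ principal curvatures are simple and the Hopf vector field has a component in each principal direction. The lines of curvature are then not circles, and there is no focal submanifold to study. Although the problem is local, we exclude this case by a global argument.

The paper is organized as follows. In Section 2 we show that every hypersurface with constant principal curvatures extends to a complete one. In Section 3 we study principal directions orthogonal to the Hopf vector field. This settles the case of a multiple principal curvature, by a variant of the reflection through a focal submanifold that is familiar from M\"{u}nzner's work \cite{Mu80}. Section 4 treats simple principal curvatures. To each point of $M$ we assign a complex hyperplane, in analogy with the duality between real hyperbolic space and de Sitter space \cite{HR93}. The points whose hyperplanes pass through a given point at infinity form a fibre bundle over $\C P^{n-2}$, and the Hopf class forces its components to be compact. Morse theory then shows that there can be only a few principal curvatures.

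\section{Preliminaries}

We normalize the holomorphic sectional curvature of $\CH$ to be $-4$, and put $m=2n-1$. Throughout, $M$ is a connected immersed real hypersurface with unit normal $\xi$, shape operator $A$ and constant principal curvatures. We write $U=-J\xi$ for the Hopf vector field, $\eta=\langle U,\cdot\rangle$, and $JX=\phi X+\eta(X)\xi$. For unit $X$ and $Y\perp X$ in the last formula below, we have (see \cite{NR97})
\begin{gather}
\nabla_XU=\phi AX,\qquad (\nabla_X\phi)Y=\eta(Y)AX-\langle AX,Y\rangle U,\label{structure}\\
(\nabla_XA)Y-(\nabla_YA)X=\eta(Y)\phi X-\eta(X)\phi Y+2\langle\phi X,Y\rangle U,\label{codazzi}\\
R(Y,X)X=-Y-3\langle Y,\phi X\rangle\phi X+\langle AX,X\rangle AY-\langle AX,Y\rangle AX.\label{gauss}
\end{gather}
Let $T_\lambda$ be the eigendistribution of a principal curvature $\lambda$, and $U_\lambda$ the projection of $U$ onto it. As $\lambda$ is constant, $(\nabla_XA)T_\lambda\perp T_\lambda$ for all $X$. So \eqref{codazzi} gives
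\begin{equation}\label{ee}
(\nabla_eA)e=3\eta(e)\phi e\qquad(e\in T_\lambda),
\end{equation}
and $\phi T_\lambda\perp T_\lambda$ wherever $U_\lambda\neq0$.

Let $(\cdot,\cdot)$ be the Hermitian form of $\C^{1,n}$ and $\langle\cdot,\cdot\rangle$ its real part. As in \cite{DDS17}, we lift $M$ to an $S^1$-invariant Lorentzian hypersurface $\tilde M$ of the anti-de Sitter space $\{\langle x,x\rangle=-1\}$, and identify vectors with their horizontal lifts. The vertical field is $V=Jx$. The shape operator of $\tilde M$ is given by $\tilde AX=AX-\eta(X)V$ and $\tilde AV=U$. Hence
\begin{equation}\label{det}
\det(\mu-\tilde A)=\chi(\mu)D(\mu),\qquad \chi(\mu)=\det(\mu-A),\qquad D(\mu)=\mu+\sum_\lambda\frac{|U_\lambda|^2}{\mu-\lambda}.
\end{equation}
If the rational function $D$ is the same at all points, then the parallel maps have constant Jacobian, so $M$ is isoparametric. The results quoted in the introduction therefore give the following.

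\begin{theorem}\label{known}
$M$ is an open part of a homogeneous hypersurface in each of these cases:
\begin{itemize}
\item[(a)] $g\leq3$ \cite{Mo85,BD06,BD07};
\item[(b)] at most two of the fields $U_\lambda$ are not identically zero \cite{Be89,DD11};
\item[(c)] $D$ does not depend on the point of $M$ \cite{DDS17}.
\end{itemize}
\end{theorem}

\begin{proposition}\label{complete}
Fix the polynomial $\chi$.
\begin{itemize}
\item[(i)] Each $|\nabla^kA|$ is bounded by a constant depending only on $k$ and $\chi$.
\item[(ii)] $M$ is real analytic and extends to a complete immersed hypersurface with the same principal curvatures.
\item[(iii)] Let $(M_k,x_k)$ be pointed complete hypersurfaces with characteristic polynomial $\chi$. After applying isometries of $\CH$, a subsequence converges to another such hypersurface, in the sense that the maps $\exp^{M_k}_{x_k}\colon\R^m\to\CH$ converge smoothly on compact sets.
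\end{itemize}
\end{proposition}

\begin{proof}
Say that a tensor has \emph{level} $k$ if it is a polynomial expression, depending only on $\chi$, in $U,\phi,A,\nabla A,\dots,\nabla^kA$. The mean curvature is constant, so the Codazzi and Ricci identities show, as in \cite{Si68}, that $\Delta\nabla^kA$ has level $k$. From $\Delta|A|^2=0$ we see that $|\nabla A|^2$ has level $0$. Suppose that $|\nabla^kA|^2$ has level $k-1$. Its Laplacian then has level $k$, and equals $2|\nabla^{k+1}A|^2+2\langle\nabla^kA,\Delta\nabla^kA\rangle$. Thus $|\nabla^{k+1}A|^2$ has level $k$, and (i) follows by induction.

The same identities show that $\nabla^kA$ is symmetric in all its $k+2$ arguments modulo terms of level $k-1$. Differentiating $\prod_\lambda(A-\lambda)=0$ shows that $\langle(\nabla^kA)X,Y\rangle$ has level $k-1$ for $X,Y\in T_\lambda$. Among $g+2$ principal vectors, two belong to the same $T_\lambda$. The projections onto the $T_\lambda$ are polynomials in $A$. Hence $\nabla^gA$ has level $g-1$.

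Along a geodesic of $M$, the position, the normal, a parallel frame and the components of $A,\dots,\nabla^{g-1}A$ therefore satisfy a closed analytic system of ordinary differential equations. By (i) its initial data lie in a compact set modulo isometries. So the germ of $\exp^M_x$ at $0$ extends to an analytic immersion into $\CH$ of a ball whose radius depends only on $\chi$. By analyticity the extension has the same principal curvatures. The maximal analytic continuation of a germ of $M$ is thus complete, which proves (ii). Statement (iii) follows from the dependence of the solutions on the initial data.
\end{proof}

From now on $M$ is complete.

\section{Principal directions orthogonal to the Hopf vector field}

\subsection{A system with constant coefficients}

Fix a principal curvature $\lambda$ and put $\omega^2=1-\lambda^2$. Let $S$ be $(\lambda-A)^{-1}$ on $T_\lambda^\perp$ and zero on $T_\lambda$. By \eqref{ee}, the equations
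\[
\dot\gamma=e,\qquad\nabla_te=3\eta(e)S\phi e
\]
define a flow on the unit sphere bundle of $T_\lambda$. The function $a=\eta(e)$ satisfies $a'=3a\langle S\phi e,U\rangle$. An orbit on which $a$ vanishes once is therefore a geodesic with $a\equiv0$. We call it a \emph{$\lambda$-line}.

Consider the variations of a $\lambda$-line through orbits for which the first variation $\delta a$ vanishes at one time, and hence at all times. Their variation fields $Y$ are Jacobi fields. Let $\LL$ be the space of pairs $(Y,Z)$, where $Y\perp e$ is such a field and $Z=(\lambda-A)Y$.

For each $t$ and $X\perp e(t)$ there is a variation through orbits with
\begin{equation}\label{data}
Y(t)=X,\qquad\nabla_tY(t)=S(\nabla_XA)e.
\end{equation}
The requirement $\delta a=0$ is at most one linear condition on $X$, and it is void if $U_\lambda\equiv0$. We call the $\lambda$-line \emph{free} if the values $Y(0)$ of the elements of $\LL$ fill $e^\perp$. This is so if $U_\lambda\equiv0$. It is also so if $U_\lambda\neq0$ at $\gamma(0)$, since we may then add a multiple of $U_\lambda$ to $\nabla_tY(0)$.

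Put $W=\phi e$. By \eqref{structure}, $\nabla_tU=\lambda W$ and $\nabla_tW=-\lambda U$, so $\mathcal H=\{e,U,W\}^\perp$ is parallel. We use the moving frame formed by $e$, $U$, $W$ and a parallel frame of $\mathcal H$. Write
\[
Y=Y_0+y_1U+y_2W,\qquad Z=Z_0+z_1U+z_2W,\qquad Y_0,Z_0\in\mathcal H.
\]
The Codazzi equation, the Jacobi equation and $\delta a=0$ give, respectively,
\[
\nabla_tZ=-y_1W-2y_2U,\qquad\nabla_t^2Y=\omega^2Y+\lambda Z+3y_2W,\qquad\langle\nabla_tY,U\rangle=\langle AY,W\rangle.
\]
In the moving frame these become
\begin{gather}
Z_0'=0,\qquad Y_0''=\omega^2Y_0+\lambda Z_0,\label{sysH}\\
z_1'=\lambda z_2-2y_2,\quad z_2'=-\lambda z_1-y_1,\quad y_1'=2\lambda y_2-z_2,\quad y_2''=4\omega^2y_2+3\lambda z_2.\label{sys}
\end{gather}
In particular $z_2''=\omega^2z_2$. The exponents of this system are $0,\pm\omega,\pm2\omega$.

\begin{lemma}\label{sqrt3}
If $\lambda$ is multiple and $U_\lambda\not\equiv0$, then $\lambda\in\{0,\pm\sqrt3\}$.
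\end{lemma}

\begin{proof}
Take a $\lambda$-line starting at a point where $U_\lambda\neq0$, and $(Y,Z)\in\LL$ with $Y(0)=U_\lambda$. Then $Z_0=0$ and $z_2'(0)\neq0$. Near $t=0$ both $Z$ and $W$ are orthogonal to $T_\lambda$ and $U$ is not, so $z_1\equiv0$. Hence $2y_2=\lambda z_2$, and the last equation in \eqref{sys} gives $\lambda(\omega^2+2)=0$.
\end{proof}

\subsection{Principal curvatures in $[-1,1]$}

\begin{lemma}\label{rank}
Suppose that $|\lambda|\leq1$ and that a $\lambda$-line exists.
\begin{itemize}
\item[(i)] If all principal curvatures are simple, then $n\leq3$.
\item[(ii)] If $\lambda=0$, then $A$ has rank at most $3$.
\item[(iii)] If $|\lambda|=1$ and $U_\lambda\equiv0$, then $g\leq3$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $\lambda\geq0$. The exponents are real. So, as $t\to\infty$, the time translates of $\LL$ converge to a space $\LL_\infty$ of solutions of \eqref{sysH} and \eqref{sys} which is invariant under $\partial=d/dt$. Let $A_\infty$ be a limit, along some $t_k\to\infty$, of the matrices of $A$ in the moving frame. It is symmetric with characteristic polynomial $\chi$. By translation invariance, $Z(t)=(\lambda-A_\infty)Y(t)$ for all $t$ and all $(Y,Z)\in\LL_\infty$.

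Let $K=\{Z(0):(Y,Z)\in\LL_\infty\}$. The data \eqref{data} are bounded by a constant times $|X|$, so they pass to the limit. Hence $K$ has codimension at most one in the image of $\lambda-A_\infty$, and equals this image if $U_\lambda\equiv0$.

Let $\LL'\subset\LL_\infty$ consist of the solutions with $y_1=y_2=z_1=z_2=0$. The constant solutions of \eqref{sys} form the line $y_2=z_2=0$, $y_1=-\lambda z_1$. So the kernel of $\partial$ on $\LL_\infty/\LL'$, and with it the cokernel, has dimension at most one. The map $(Y,Z)\mapsto Z_0$ vanishes on $\partial\LL_\infty$. If $(Y,Z)\in\LL'$, then applying $\omega^2-\partial^2$ shows that $(-\lambda Z,\omega^2Z)\in\LL_\infty$, that is, $\lambda A_\infty Z=Z$. Therefore
\begin{equation}\label{K}
K\subset\ker(\lambda A_\infty-1)+\spn\{U,W,v\}
\end{equation}
for some $v\in\mathcal H$. For $\lambda=1$ the first summand can be omitted, because the kernel and the image of $1-A_\infty$ meet trivially.

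In case (i) we get $m-2\leq\dim K\leq4$, so $n\leq3$.

In case (ii) a constant element of $\LL_\infty$ has $Y=0$, and hence $Z=0$. Thus $\partial$ is bijective on $\LL_\infty$, so $Z_0=0$ for all its elements and $\dim K\leq2$.

In case (iii) suppose that $z_2\not\equiv0$ for some $(Y,Z)\in\LL_\infty$. Since $z_2''=0$, we may assume after differentiating that $z_2$ is a nonzero constant. Then $\partial^3(Y,Z)=6z_2(U,-U)$, so $U$ is an eigenvector of $A_\infty$. Next, $\partial^2(Y,Z)\equiv(Z_0+3z_2W,0)$ modulo multiples of $U$. So $Z_0+3z_2W$ lies in $\ker(1-A_\infty)$ and is orthogonal to $Z$. This says $|Z_0|^2+3z_2^2=0$, which is absurd. Hence $K\subset\spn\{U,v\}$, and $1-A$ has rank at most two.
\end{proof}

\subsection{Reflection}

For $\lambda\neq0,\pm1$ we put
\[
\theta=\frac{1+\lambda^2}{2\lambda},\qquad\mu^*=\frac{\theta\mu-1}{\mu-\theta},\qquad N(\mu)=\mu^2-3\theta\mu+3\theta^2-1,\qquad P(\mu)=(\mu-\theta)^m\frac{\chi(\mu^*)}{\chi(\mu)}.
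\]
The involution $\mu\mapsto\mu^*$ fixes $\lambda$, so $P$ is finite and nonzero at $\lambda$. For $|\lambda|\neq1$ we also put
\[
\alpha=-\frac{\lambda}{\omega^2},\qquad\beta=\frac{\lambda(3-\lambda^2)}{\omega^4}.
\]

\begin{lemma}\label{reflection}
Suppose that a free $\lambda$-line starts at $x$. If $\lambda=0$, then $\chi(-\mu)=-\chi(\mu)$. If $\lambda\neq0,\pm1$, then there is a real number $\kappa$ such that at $x$
\begin{equation}\label{TQ}
N(\mu)D(\mu)=(\mu-\theta)^3+\kappa P(\mu).
\end{equation}
\end{lemma}

\begin{proof}
Choose $m-1$ elements of $\LL$ whose values $Y(0)$ form a basis of $e^\perp$. We regard them as the columns of square matrices $Y(t)$, $Z(t)$ in the moving frame. Then
\begin{equation}\label{wronski}
\det\bigl(sY(t)+Z(t)\bigr)=\det Y(t)\cdot\chi(\lambda+s)/s.
\end{equation}
Both sides are entire in $t$, and we evaluate them at $t^*=\pi i/\omega$.

Put $u=y_1+\lambda z_1=-z_2'$. The functions $Y_0-\alpha Z_0$, $z_2$ and $u$ have exponents $\pm\omega$, so they change sign from $0$ to $t^*$. The functions $Z_0$, $y_2-\alpha z_2$ and $z_1+\beta u$ have exponents in $\{0,\pm2\omega\}$, so they keep their values. In terms of the values at $0$, the $\mathcal H$-, $W$- and $U$-components of $sY(t^*)+Z(t^*)$ are therefore
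\begin{gather*}
(1+2\alpha s)Z_0-sY_0,\qquad sy_2-(1+2\alpha s)z_2,\\
sy_1+z_1+2\bigl(\beta-s(1+\lambda\beta)\bigr)u.
\end{gather*}
If $\lambda=0$, these are up to sign the components of $Z-sY$, and the first claim follows.

Otherwise let $s=\mu^*-\lambda$, $r=\mu-\lambda$ and $k=\theta-\lambda$. Then $1/r+1/s=1/k=-2\alpha$, and the three components equal
\[
-\frac sr(Z_0+rY_0),\qquad\frac sr(z_2+ry_2),\qquad-\frac{s}{rk^3}\bigl((\theta^3-\mu)(z_1+ry_1)+N(\mu)y_1\bigr).
\]
Now $Z+rY=(\mu-A)Y$ and $y_1=\eta(Y)$. So the left side of \eqref{wronski} is a nonzero constant times
\[
\Bigl(\frac sr\Bigr)^{m-1}\frac{\chi(\mu)}{r}\Bigl(\theta^3-\mu+N(\mu)\langle(\mu-A)^{-1}U,U\rangle\Bigr).
\]
The last factor is $N(\mu)D(\mu)-(\mu-\theta)^3$, and $r/s=(\mu-\theta)/k$. This gives \eqref{TQ}.
\end{proof}

\begin{theorem}\label{multiple}
Suppose that some principal curvature $\lambda$ is multiple or satisfies $U_\lambda\equiv0$. Then $M$ is an open part of a homogeneous hypersurface.
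\end{theorem}

\begin{proof}
For each such $\lambda$, free $\lambda$-lines start at all points of a nonempty open set. If $\lambda=0$, the rank of $A$ is even by Lemma~\ref{reflection} and at most $3$ by Lemma~\ref{rank}, so $g\leq3$. If $\lambda=\pm1$, then $g\leq3$ by Lemmas~\ref{sqrt3} and~\ref{rank}. By Theorem~\ref{known} we may therefore assume that no such $\lambda$ is $0$ or $\pm1$, and that $D$ is not constant on $M$. We derive a contradiction.

For each such $\lambda$, the function $\kappa$ in \eqref{TQ} is analytic and nonconstant. So $P/N$ is a multiple of the difference of two of the functions $D$, and has only simple poles. This excludes $\lambda=\pm\sqrt3$, where $N=(\mu-\lambda)^2$. By Lemma~\ref{sqrt3}, $U_\lambda\equiv0$ for every multiple principal curvature.

We now fix one $\lambda$ as in the statement. Then $U_\lambda\equiv0$, $\beta\neq0$, and \eqref{TQ} holds on all of $M$. The function $\kappa$ has no zeros. Indeed, at a zero we would have $D=(\mu-\theta)^3/N$. Since $N(\theta)>0$, the roots of $N$ would be poles of $D$, so they would be real, distinct and on the same side of $\theta$. The two residues would have opposite signs, contrary to \eqref{det}.

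By Theorem~\ref{known}(b) we may assume that there is a principal curvature $\lambda'$ with $N(\lambda')\neq0$ and $U_{\lambda'}\not\equiv0$. It is simple. Taking residues in \eqref{TQ} shows that $|U_{\lambda'}|^2$ is a nonzero constant times $\kappa$. We also have $N(\lambda)=\omega^2(3-\lambda^2)/(4\lambda^2)\neq0$ and $(\lambda-\theta)^3/N(\lambda)=-1/(2\beta)$. Evaluating \eqref{TQ} at $\lambda$ we see that $D(\lambda)$ is not constant, and that
\begin{equation}\label{square}
|U_{\lambda'}|^2=C\Bigl(D(\lambda)+\frac1{2\beta}\Bigr)\neq0\quad\text{on }M,
\end{equation}
with a constant $C$.

Consider a point where $D(\lambda)\neq0$. Near it $\ker(\lambda-\tilde A)=T_\lambda$. So $c=\lambda x+\xi$ maps $\tilde M$ locally onto an $S^1$-invariant submanifold of the quadric $\{\langle c,c\rangle=\omega^2\}$, whose tangent space $E$ is the orthogonal complement of $T_\lambda$ in $T\tilde M$. We have $x=\alpha c+\nu$, where $\nu=(x+\lambda\xi)/\omega^2$ is normal to this submanifold and $\langle\nu,\nu\rangle=-1/\omega^2$. If $B_\nu$ is its shape operator, the inverse of $\lambda-\tilde A$ on $E$ is $\tilde S=\alpha-B_\nu$. The invariance under $S^1$ gives $B_\nu Jc=-J\nu$. Since $V=\alpha Jc+J\nu$, we obtain
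\begin{equation}\label{G}
-\frac1{D(\lambda)}=\langle\tilde SV,V\rangle=\beta-b,\qquad b=\langle B_\nu J\nu,J\nu\rangle.
\end{equation}

Along the horizontal lift of a $\lambda$-line through our point, $c$ and $E$ are constant and $\nu''=\omega^2\nu$. Thus $\tilde S$, $V$, $U=\lambda V-Jc$ and $b$ are Laurent polynomials in $\tau=e^{\omega t}$, and $b$ is odd. We complexify $E$ and let $\tau$ range over $\C^*$. The operator
\[
S=\tilde S-(\beta-b)^{-1}\langle\tilde SV,\cdot\rangle\tilde SV
\]
is holomorphic where $b\neq\beta$. The projection onto $T_{\lambda'}$ is a fixed polynomial in $S$. It therefore extends as a holomorphic symmetric idempotent of rank one. Hence $|U_{\lambda'}|^2$ is locally the square of a holomorphic function on $\{b\neq\beta\}$. By \eqref{square} and \eqref{G} it is a constant multiple of $(\beta+b)/(\beta-b)$. So all zeros of $\beta+b$ in $\C^*$ have even order. Since $b$ is odd, the same holds for $\beta-b$.

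Suppose $b\not\equiv0$, and regard $b$ as a rational function of degree $d$. Its values at $0$ and $\infty$ lie in $\{0,\infty\}$. Its ramification is at least $d/2$ over each of $\pm\beta$. Over $\infty$ it is $d-2$ if both $0$ and $\infty$ are poles, and $d-1$ otherwise. The total ramification is $2d-2$. So both points are poles, and every critical value of $b$ on $\C^*$ is $\pm\beta$.

For real $t$ the function $b$ is real, and it is either periodic or unbounded at both ends. It thus has a critical point or takes every real value. In both cases $b=\pm\beta$ at some real $t$. But \eqref{square} and \eqref{G} hold for all real $t$ by analyticity, and they exclude both values.

Hence $b\equiv0$, so $D(\lambda)=-1/\beta$ wherever $D(\lambda)\neq0$. This contradicts the fact that $D(\lambda)$ is not constant.
\end{proof}

\section{Simple principal curvatures}

The aim of this section is the following result.

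\begin{theorem}\label{simple}
For $n\geq4$ there is no real hypersurface in $\CH$ whose principal curvatures are all constant and simple.
\end{theorem}

Suppose that $M$ is one. Let $\lambda_1>\dots>\lambda_m$ be its principal curvatures, $e_1,\dots,e_m$ a local orthonormal principal frame, and $a_j=\eta(e_j)$. Homogeneous hypersurfaces have $g\leq5<m$, so by Theorem~\ref{multiple} no $a_j$ vanishes identically. By Lemma~\ref{rank}(i) and Proposition~\ref{complete}(iii) there is $\delta>0$ such that
\begin{equation}\label{gap}
|a_j|\geq\delta\quad\text{whenever }|\lambda_j|\leq1,
\end{equation}
on every hypersurface with these principal curvatures. Let $p$ be the number of $\lambda_j>1$ and $q$ the number of $\lambda_j<-1$. We shall show first that $p+q\geq m-2$, and then that this is impossible.

\subsection{Two lemmas}

\begin{lemma}\label{sign}
If no principal curvature lies in $(-1,1)$, then all have the same sign.
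\end{lemma}

\begin{proof}
Otherwise $\lambda_i=r\geq1$ and $\lambda_{i+1}=-s\leq-1$ for some $i$, and we may assume $r\geq s$. Put $X=e_i$, $Y=e_{i+1}$, $d=r+s$ and $w=\langle\phi X,Y\rangle$. Differentiating \eqref{codazzi}, and using \eqref{structure}, \eqref{gauss} and the Ricci identity, we get
\[
\langle(\nabla^2_{X,X}A)Y,Y\rangle-\langle(\nabla^2_{Y,Y}A)X,X\rangle=d(rs+1+6w^2)-3sa_i^2-3ra_{i+1}^2.
\]
Let $u_k=\langle(\nabla_XA)Y,e_k\rangle$ and $v_k=\langle(\nabla_YA)X,e_k\rangle$, so that $u_{i+1}=v_i=0$. Since the second derivatives of the eigenvalues vanish, the left side equals
\[
2\sum_{k\neq i}\frac{v_k^2}{r-\lambda_k}+2\sum_{k\neq i+1}\frac{u_k^2}{s+\lambda_k}\leq\frac2d\sum_k(u_k-v_k)^2=\frac2d\,(a_i^2+a_{i+1}^2+4w^2).
\]
The inequality holds for each $k$ separately, by the Cauchy--Schwarz inequality and because no $\lambda_k$ lies between $-s$ and $r$. The last equality is \eqref{codazzi}. As $6d^2>8$, it follows that
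\[
d^2(rs+1)\leq(2+3dr)(a_i^2+a_{i+1}^2).
\]
On the other hand $d(rs+1)\geq(r+1)^2\geq3r+1$, so $d^2(rs+1)\geq3dr+2$. Thus $a_i^2+a_{i+1}^2=1$ everywhere, and the other $a_k$ vanish identically. This is a contradiction.
\end{proof}

We do not know that $M$ is properly immersed, so we need Morse theory for functions that need not be proper. The next lemma is a homological version of Omori's maximum principle \cite{Om67}. Homology has coefficients in $\mathbb Z_2$.

\begin{lemma}\label{morse}
Let $f\colon M\to[-\infty,\infty)$ be continuous, and smooth where it is finite. Let $a$ be a regular value, and suppose that $H_j(M,\{f<a\})\neq0$. Then there are points $x_k$, and nondegenerate quadratic forms $Q_k$ of index $j$ on $T_{x_k}M$, such that $\nabla f(x_k)\to0$ and $Q_k-\Hess f(x_k)\to0$.
\end{lemma}

\begin{proof}
Since $M$ is complete with bounded curvature, it carries a smooth proper function $\rho\geq0$ with bounded gradient and Hessian \cite{Ta10}. Take a relative cycle that represents a nonzero class, and let $\varepsilon>0$. Composing $\rho$ with a slowly decreasing function, we find a compactly supported $\psi\geq0$ with $|\nabla\psi|,|\Hess\psi|<\varepsilon$ such that the cycle lies in $\{f<a+\psi\}$.

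On $\{\psi>0\}$ consider $F=(f-a)/\psi$. At its critical points $\nabla f=F\nabla\psi$ and $\psi\Hess F=\Hess f-F\Hess\psi$. As $a$ is regular and $\nabla\psi=0$ where $\psi=0$, the critical points with $0\leq F\leq1$ form a compact subset of $\{\psi>0,\ F>0\}$. After a $C^2$-small perturbation of $f$ near this set, they are nondegenerate and none has $F=1$.

The sets $\{f<a+s\psi\}$, $0\leq s\leq1$, differ only within a compact set. By the usual Morse theory, the last arises from the first by attaching one handle for each of these critical points. Some handle has index $j$. At the corresponding point we take $Q=\psi\Hess F$, and then we let $\varepsilon\to0$.
\end{proof}

\subsection{Functions associated with a point at infinity}

Let $\ell\in\C^{1,n}$ be a nonzero null vector and $\mu\in\R$. Put
\[
c_\mu=\mu x+\xi,\qquad\Phi_\mu=(c_\mu,\ell),\qquad h=|(x,\ell)|>0.
\]
Both $h$ and $|\Phi_\mu|$ are functions on $M$, and $\log h$ is the restriction of a Busemann function. We have $|(\xi,\ell)|\leq h$ and $dc_\mu=\mu-\tilde A$.

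We call $x$ a \emph{normal point of sign} $\sigma\in\{\pm1\}$ if $\ell$ is a complex multiple of $x+\sigma\xi$. The normal points are the critical points of $h$. If we choose the lift of a point so that $\Phi_\mu>0$, the gradient of $|\Phi_\mu|$ on $\tilde M$ is $(\mu-\tilde A)\ell^\top$, where $\ell^\top$ is the part of $\ell$ tangent to $\tilde M$. So where $\mu-\tilde A$ is invertible and $\Phi_\mu\neq0$, the critical points of $|\Phi_\mu|$ are again the normal points.

Along a horizontal geodesic with velocity $X$ we have $x''=|X|^2x+\langle AX,X\rangle\xi$ and
\[
\xi'=-AX+\eta(X)V,\qquad\xi''\equiv-\langle AX,X\rangle x-\bigl(|AX|^2-\eta(X)^2\bigr)\xi\mod T\tilde M.
\]
At a point with $\ell=x+\sigma\xi$, half the Hessians of $h^2$ and of $|\Phi_\mu|^2$ are therefore
\begin{align}
Q^\sigma(X)&=\langle(1-\sigma A)X,X\rangle+\eta(X)^2,\label{Qh}\\
Q^\sigma_\mu(X)&=(1-\sigma\mu)\Bigl(\eta(X)^2-\langle(A-\mu)(A-\sigma)X,X\rangle\Bigr)+\eta\bigl((A-\mu-\sigma)X\bigr)^2.\label{Qmu}
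\end{align}

\begin{lemma}\label{index}
Assume $\sigma\mu<1$. Let $I$ be the closed interval with endpoints $\mu$ and $\sigma$, and let $d$ be the number of principal curvatures outside $I$.
\begin{itemize}
\item[(i)] $Q^\sigma_\mu$ has at least $d-2$ negative eigenvalues. It has at least $d-1$ if $\mu=\lambda_i$ and $a_i\neq0$.
\item[(ii)] If $|\mu|<1$, then $Q^\sigma_\mu$ is positive definite on the sum of the $T_\lambda$ with $\lambda\in I$.
\item[(iii)] $Q^\sigma$ has at least $m-\max\{p,q\}$ positive eigenvalues.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), restrict to the sum of the $T_\lambda$ with $\lambda\notin I$, enlarged by $\R e_i$ in the second case. There $Q^\sigma_\mu$ is negative definite on the common kernel of the two linear forms that are squared in \eqref{Qmu}.

In (ii) all three terms of \eqref{Qmu} are nonnegative. If they vanish, then $X$ is a sum of vectors $X_\mu\in\ker(A-\mu)$ and $X_\sigma\in\ker(A-\sigma)$ with
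\[
\eta(X_\mu)+\eta(X_\sigma)=0=\sigma\eta(X_\mu)+\mu\eta(X_\sigma).
\]
Hence $X=0$ by \eqref{gap}. In the same way, $Q^\sigma$ is positive definite on the sum of the $T_\lambda$ with $\sigma\lambda\leq1$.
\end{proof}

We call $\mu\in(-1,1)$ a \emph{gap} if $\mu-\tilde A$ has uniformly bounded inverse on $\tilde M$. Norms are taken in the Riemannian metric obtained by changing the sign on $V$. By \eqref{det}, $\det(\lambda_i-\tilde A)=\chi'(\lambda_i)a_i^2$. So \eqref{gap} shows that every principal curvature in $(-1,1)$ is a gap. If there is none, then $0$ is a gap by Lemma~\ref{sign} and \eqref{det}.

Let $\mu$ be a gap, let $f$ be $\log|\Phi_\mu|$ or $\log h$, and suppose that $\nabla f(x_k)\to0$. Rescale $\ell$ so that $h(x_k)=1$, and pass to a limit by Proposition~\ref{complete}(iii). The formula for the gradient shows that the limit point is a normal point. So a subsequence of $\Hess f(x_k)$ converges to a positive multiple of $Q^\sigma_\mu$ or $Q^\sigma$, respectively, on a hypersurface with the same principal curvatures. Thus Lemma~\ref{index} restricts the degrees $j$ that can occur in Lemma~\ref{morse}.

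For a gap $\mu$ the vector $c_\mu$ is spacelike, and $c_\mu^\perp$ defines a complex hyperplane of $\CH$. The zeros of $\Phi_\mu$ are the points whose hyperplane has $[\ell]$ in its boundary. The next result is the key step.

\begin{proposition}\label{compact}
If $\mu$ is a gap, then $\Sigma=\{\Phi_\mu=0\}$ is a closed submanifold of $M$ of codimension two, and each of its components is compact.
\end{proposition}

\begin{proof}
In this proof orthogonal complements refer to the Hermitian form. The differential of $c_\mu$ maps $T_x\tilde M$ onto itself, and $T_x\tilde M$ contains the positive definite complex subspace $\{x,\xi\}^\perp$. At a point of $\Sigma$ the null vector $\ell$ lies in $c_\mu^\perp=\C(x+\mu\xi)\oplus\{x,\xi\}^\perp$, so it has a nonzero component in $\{x,\xi\}^\perp$. Hence $d\Phi_\mu$ is onto $\C$, which proves the first claim.

The Hermitian form is positive definite on $\ell^\perp/\C\ell\cong\C^{n-1}$, and $\langle c_\mu,c_\mu\rangle=1-\mu^2$. So we have a map
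\[
\pi\colon\Sigma\to\mathbb P(\ell^\perp/\C\ell)=\C P^{n-2},\qquad\pi(x)=[c_\mu(x)].
\]
The subspace $\{x,\xi,\ell\}^\perp$ has complex dimension $n-2$. It maps isometrically onto the orthogonal complement of $c_\mu$ in $\ell^\perp/\C\ell$. Its preimage under $\mu-\tilde A$ is tangent to the lift of $\Sigma$. This preimage projects to a distribution on $\Sigma$ which $d\pi$ maps isomorphically onto $T\C P^{n-2}$, with uniformly bounded inverse because $\mu$ is a gap.

Since $M$ is complete and $\Sigma$ is closed, every path in $\C P^{n-2}$ lifts along this distribution. By Ehresmann's argument, each component $\Sigma_0$ of $\Sigma$ is a fibre bundle over $\C P^{n-2}$. The fibre is one-dimensional, and it is connected because the base is simply connected.

Each point of $M$ has exactly one lift with $(x,\ell)>0$. Hence $\pi$ factors through the Hopf map $S^{2n-3}\to\C P^{n-2}$, and it induces the zero map on $H^2(\C P^{n-2})\neq0$. If the fibre were $\R$, then $\pi|_{\Sigma_0}$ would be a homotopy equivalence. So the fibre is a circle, and $\Sigma_0$ is compact.
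\end{proof}

\begin{proposition}\label{bounded}
There is a null vector $\ell$ with $\inf_Mh>0$. Moreover, $p+q\geq m-2$.
\end{proposition}

\begin{proof}
We first choose a gap $\mu$ for which $Q^{1}_\mu$ and $Q^{-1}_\mu$ always have at least two negative eigenvalues. If no principal curvature lies in $(-1,1)$, take $\mu=0$. Then $d\geq m-1$ in Lemma~\ref{index}(i), which is enough.

Otherwise we take $\mu=\lambda_i$ for an \emph{admissible} index $i$. If $p+q\leq m-3$, this means $p+2\leq i\leq m-q-1$. If $p+q\geq m-2$, it means $|\lambda_i|<1$. Choose $i$ admissible and closest to $n$. After reversing $\xi$ we may assume $i\geq n$. For $\sigma=-1$ we have $d=q+i-1\geq3$. For $\sigma=1$ we have $d=p+m-i$. This is at least $n-1\geq3$ if $i=n$. If $i>n$, then $i-1$ is not admissible, so $i\leq p+2$ and $d\geq m-2$. In all cases Lemma~\ref{index}(i) gives two negative eigenvalues.

Choose $\ell$ orthogonal to $c_\mu$ at some point, so that $\Sigma\neq\emptyset$. Let $T$ be a compact tubular neighbourhood of a component $\Sigma_0$, with $\Phi_\mu\neq0$ on $\partial T$. Choose a regular value $a$ of $|\Phi_\mu|$ with $0<a<\min_{\partial T}|\Phi_\mu|$, and put $M_a=\{|\Phi_\mu|<a\}$. Lemma~\ref{morse}, applied to $\log|\Phi_\mu|$, gives $H_1(M,M_a)=0$. So $M_a$ is connected, and therefore
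\[
\Sigma_0\subset M_a\subset T.
\]
Outside the compact set $T$ we have $2h\geq|\Phi_\mu|\geq a$. This proves the first claim.

Now suppose $p+q\leq m-3$. By the choice of $i$, each of the intervals $[-1,\mu]$ and $[\mu,1]$ contains at least two principal curvatures. By Lemma~\ref{index}(ii), both forms $Q^{\pm1}_\mu$ have at least two positive eigenvalues. So $H_{m-1}(M,M_a)=0$, and $H_{m-2}(M_a)$ injects into $H_{m-2}(M)$. The fundamental class of $\Sigma_0$ is nonzero in $H_{m-2}(T)$, and hence in $H_{m-2}(M_a)$. Thus $H_{m-2}(M)\neq0$.

On the other hand, $\log h$ is bounded below, and both forms $Q^{\pm1}$ have at least three positive eigenvalues by Lemma~\ref{index}(iii). Lemma~\ref{morse}, applied to $\log h$ and an empty sublevel set, gives $H_{m-2}(M)=0$. This is a contradiction.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{simple}]
We have $p+q\geq m-2\geq5$, so after reversing $\xi$ we may assume $p\geq3$. Put $i=p-2$ and $\mu=\lambda_i>1$, and take $\ell$ as in Proposition~\ref{bounded}. Since
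\[
(\mu-1)h\leq|\Phi_\mu|\leq(\mu+1)h,
\]
the function $|\Phi_\mu|$ has positive infimum, and $h$ is bounded above and below along a minimizing sequence. We move the points of this sequence to a fixed point by isometries and apply Proposition~\ref{complete}(iii). The images of $\ell$ subconverge to a nonzero null vector. Replacing $M$ and $\ell$ by the limits, we may assume that $|\Phi_\mu|$ attains a positive global minimum at a point $x_0$.

No minimum point is a normal point of sign $+1$. Indeed, $\lambda_{p-1}$ and $\lambda_p$ lie in $(1,\mu)$. So \eqref{Qmu} shows that $Q^1_\mu(X)<0$ for each nonzero $X\in\spn\{e_{p-1},e_p\}$ with $\eta((A-\mu-1)X)=0$.

Suppose that $a_i(x_0)\neq0$. Then $\mu-\tilde A$ is invertible at $x_0$, so $x_0$ is a normal point, necessarily of sign $-1$. There are $d=p-3+q\geq2$ principal curvatures outside $[-1,\mu]$. By Lemma~\ref{index}(i), $Q^{-1}_\mu$ has a negative eigenvalue. This is impossible at a minimum.

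Hence $a_i(x_0)=0$, and a $\mu$-line passes through $x_0$. Lift it horizontally, with $\Phi_\mu>0$ at the initial point. With the notation of Section 3 for $\lambda=\mu$, the vector $c=c_\mu$ is constant along the lift, and $x=\alpha c+\nu$. Since $\omega^2<0$, the vector $\nu(t)$ runs through a circle about the origin in the spacelike plane $\Pi$ spanned by $\nu(0)$ and $e(0)$.

The function $\Phi_\mu$ is constant on this curve, so all its points are minima. Thus $\ell^\top\in\ker(\mu-\tilde A)$ at each of them. As $\langle\ell,Jc\rangle=0$, we have $\langle\ell,V\rangle=\langle\ell,J\nu(t)\rangle$, which vanishes for some $t$. At that time $\ell^\top$ is a horizontal vector in $\ker(\mu-\tilde A)$, so it is a multiple of $e$. Therefore
\[
\ell\in\spn_\R\{x,\xi,e\}=\R c\oplus\Pi.
\]
The null vector $x+\sigma\xi$ is a multiple of $c+\sigma\omega^2\nu$. As $\nu$ runs through the circle, the vectors $c+\omega^2\nu$ span all null lines of $\R c\oplus\Pi$. So some point of the curve is a normal point of sign $+1$. It is a minimum point, and this contradiction completes the proof.
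\end{proof}

\begin{proof}[Proof of the Main Theorem]
Homogeneous hypersurfaces have constant principal curvatures. Conversely, let $M$ have constant principal curvatures. By Proposition~\ref{complete} we may assume that $M$ is complete. If $n=2$, Theorem~\ref{known}(a) applies. If $n=3$ and $g\leq4$, some principal curvature is multiple. If $n\geq4$, the same is true by Theorem~\ref{simple}. In both cases $M$ is an open part of a homogeneous hypersurface by Theorem~\ref{multiple}.
\end{proof}

\end{document}
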